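\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\YY}{\mathbb Y}
\newcommand{\e}{\varepsilon}
\newcommand{\sgn}{\operatorname{sign}}

\title{Percentile bootstrap intervals for the current status model\\ and other non-regular problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The bootstrap does not reproduce the limit distribution of the maximum likelihood estimator (MLE) in the current status model. We show that the percentile interval is nevertheless asymptotically valid, whether one resamples the data or resamples from the MLE. The reason is general. For an arbitrary estimator based on independent observations, percentile intervals from random half-samples have at least their nominal coverage, up to explicit error terms, if the estimator is median unbiased and no single observation is decisive. No rate of convergence or limit distribution is needed, and the bound holds in finite samples with absolute constants. The same is true of Efron's bootstrap if the estimator is insensitive to ties. The intervals are exact at all levels only in the asymptotically linear case. The proof rests on an isoperimetric inequality for bootstrap probabilities.
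\end{abstract}

\section{Introduction}

In the current status model an event time $X$ with distribution function $F_0$ is never seen. One records an inspection time $T$, which is independent of $X$ and has distribution function $G$, together with the indicator $\Delta=1_{\{X\le T\}}$. Given $n$ independent copies of $(T,\Delta)$, the maximum likelihood estimator (MLE) $\hat F_n$ maximizes
\[
\sum_{i=1}^n\bigl[\Delta_i\log F(T_i)+(1-\Delta_i)\log\{1-F(T_i)\}\bigr]
\]
over all distribution functions $F$. If $F_0$ and $G$ have continuous positive derivatives near $t$, then by Groeneboom and Wellner (1992)
\begin{equation}\label{chernoff}
n^{1/3}\{\hat F_n(t)-F_0(t)\}\stackrel{\mathcal D}{\longrightarrow}
\bigl[4F_0(t)\{1-F_0(t)\}F_0'(t)/G'(t)\bigr]^{1/3}\,\mathbb C,
\end{equation}
where $\mathbb C$ has Chernoff's distribution.

The two derivatives in \eqref{chernoff} make confidence intervals hard to construct. Banerjee and Wellner (2005) invert a likelihood ratio test, and Deng, Han and Zhang (2021) standardize by the size of a block of the MLE. Both use critical values from a special limit experiment. Sen and Xu (2015) resample from a smooth estimate of $F_0$. Groeneboom and Hendrickx (2016, 2017) bootstrap the smoothed MLE, which gives shorter intervals but requires a bandwidth and a treatment of the bias.

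The simplest approach, bootstrapping the MLE itself, has been abandoned. Abrevaya and Huang (2005) and Kosorok (2008) showed that the ordinary bootstrap is inconsistent for cube root estimators. Sen, Banerjee and Woodroofe (2010) showed, for the Grenander estimator, that resampling from the MLE is inconsistent too. Groeneboom and Hendrickx (2016) regret the reputation that these results have given the bootstrap. They conjecture that resampling from the MLE can still give pointwise intervals, provided that a suitable functional is used.

Inconsistency means that the law of $\hat\theta^*-\hat\theta$ does not estimate that of $\hat\theta-\theta$. It does not settle the behavior of the percentile interval of Efron (1981), whose endpoints are just two quantiles of $\hat\theta^*$. In simulations for a mode estimator, L\'eger and MacGibbon (2006) found that the basic bootstrap interval undercovers badly, while the percentile interval overcovers. Chakraborty and Ghosal (2021) derived the limiting coverage of projection-posterior intervals in monotone regression and found numerically that it exceeds the nominal level. Groeneboom and Jongbloed (2023) connect those intervals with the percentile bootstrap.

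We show that overcoverage is a general law, which has nothing to do with monotonicity or cube root rates. For \emph{any} estimator computed on a random half of the sample, the percentile interval $C_\alpha$ satisfies
\begin{equation}\label{headline}
P\{\theta\notin C_\alpha\}\le\alpha+11\,(b+\alpha^2/4)^2+K\e^{1/13},\qquad 0<\alpha\le1/5.
\end{equation}
Here $b$ is the median bias, $\e$ is the probability that deleting one observation can change the sign of the estimation error, and $K$ is an absolute constant. If $b=0$ and $\alpha=0.05$, the middle term is below $5\cdot10^{-6}$. For Efron's bootstrap the same bound holds with a further term that measures sensitivity to ties. We also characterize the estimators for which the intervals are exact. In the current status model we prove that the percentile interval for $F_0(t)$ is valid under half-sampling, under Efron's bootstrap and under resampling from the MLE. The last statement gives a positive answer to the conjecture above, with the MLE itself as the functional.

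The closest general results known to us are the following. Hartigan (1969) showed that random subsamples give exact intervals for location estimators under symmetry. Subsampling (Politis and Romano, 1994) needs a limit distribution, a rate and a subsample size. The reshaped bootstrap of Cattaneo, Jansson and Nagasawa (2020) needs an estimate of a Hessian. The HulC of Kuchibhotla, Balakrishnan and Wasserman (2024) needs only control of the median bias, and we take that quantity from them. It splits the sample into five or six disjoint parts at the 95\% level, and in regular problems it is longer than the Wald interval by a constant factor. The half-sample interval has no such loss. Our characterization of exactness is in the spirit of Mammen (1992), who showed for linear statistics that the bootstrap works exactly when asymptotic normality holds.

Section \ref{sec:general} contains the general theory, Section \ref{sec:cs} treats the current status model, and Section \ref{sec:other} gives further examples. Section \ref{sec:remarks} discusses what remains open. The proofs are in the Appendix, Section \ref{sec:app}.

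Our tools come from Gaussian isoperimetry. If both the data and the resampling noise are exactly Gaussian, the key inequality follows from two classical facts. The probit of a Gaussian-smoothed function is Lipschitz (see Bakry and Ledoux, 1996), and Lipschitz functions obey the isoperimetric inequality of Borell (1975) and Sudakov and Tsirelson (1978). The task is to prove such a statement for arbitrary data and real resampling schemes, where a Gaussian approximation may not be available. We adapt the induction of Bobkov (1997) to deletions of observations. That small influences lead to Gaussian extremal bounds is the theme of Mossel, O'Donnell and Oleszkiewicz (2010), and carrying third-moment errors through such an induction is an idea of De, Mossel and Neeman (2016).

\section{Percentile intervals for an arbitrary estimator}\label{sec:general}

Let $Z_1,\dots,Z_n$, $n\ge2$, be independent random elements of arbitrary measurable spaces. They need not be identically distributed. A resample is described by weights $W_1,\dots,W_n$, independent of the data and drawn in one of two ways.
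\begin{itemize}
\item[(H)] \emph{Half-sampling.} The $W_i$ are independent and equal to $0$ or $2$, each with probability $1/2$.
\item[(E)] \emph{Efron's bootstrap.} $W_i$ is the number of times that $i$ occurs among independent uniform draws $J_1,\dots,J_n$ from $\{1,\dots,n\}$.
\end{itemize}
The resampled estimate $\hat\theta^*$ may be any real measurable function of the weights and the data that does not involve $Z_i$ when $W_i=0$. Under (H) one simply applies the estimator to the retained observations.

We write $P^*$ and $E^*$ for probability and expectation given the data, and $P$ and $E$ for their unconditional versions. The standard normal density and distribution function are $\varphi$ and $\Phi$, and $N$ is a standard normal variable. The Euclidean norm is $\|\cdot\|$. The letter $K$ stands for absolute constants, which may change from line to line.

\subsection{Coverage}

The percentile interval is
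\[
C_\alpha=\bigl\{x:\ P^*(\hat\theta^*\le x)\ge\alpha/2,\ \ P^*(\hat\theta^*\ge x)\ge\alpha/2\bigr\}.
\]
Fix a target $\theta\in\R$. The median bias of the resampled estimate is
\[
b=\max\bigl\{0,\ P(\hat\theta^*<\theta)-\tfrac12,\ P(\hat\theta^*>\theta)-\tfrac12\bigr\}.
\]
Under (H), with i.i.d.\ data, a resample is an ordinary sample of binomial size. So $b\to0$ for every asymptotically median unbiased estimator.

Choose $w\in[0,1]$ such that
\begin{equation}\label{deff}
f=1_{\{\hat\theta^*<\theta\}}+w1_{\{\hat\theta^*=\theta\}}
\end{equation}
satisfies $|Ef-\frac12|=b$. Coverage is governed by the bootstrap probability $U=E^*f$. We measure the influence of $Z_i$ on $U$ by
\[
d_i=U-U_i,\quad\text{where }U_i=E^*(f\mid W_i=0),\qquad\text{and by}\qquad a_i=E^*\{f\,(W_i-1)\}.
\]
These are the jackknife and the infinitesimal jackknife influences; see Efron (2014) for the latter. Note that $U_i$ does not depend on $Z_i$. Put
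\begin{equation}\label{defrho}
R=\max_i|d_i|+\|d-a\|,\qquad \rho=ER .
\end{equation}
Under (H) we have $d=a$, so $\rho$ is the expected largest influence. Under (E), $d_i-a_i$ compares the effect of deleting $Z_i$ with the effect of duplicating it. The second term of $R$ therefore measures sensitivity to ties.

\begin{theorem}\label{th:cover}
The following bounds hold under (H) and (E), for all $n$, all distributions of the data, all estimators, all $\theta$ and $0<\alpha\le1/5$.
\begin{itemize}
\item[(i)] $P\{\theta\notin C_\alpha\}\le\alpha+11\,(b+\alpha^2/4)^2+K\rho^{1/13}$.
\item[(ii)] If $1/2$ is a median of $U$, then each of the events $\{\theta<\min C_\alpha\}$ and $\{\theta>\max C_\alpha\}$ has probability at most $\alpha/2+K\rho^{1/13}$.
\item[(iii)] If $\hat\theta^*_1,\dots,\hat\theta^*_B$ come from $B$ conditionally independent resamples, then
\[
P\Bigl\{\theta\notin\bigl[\min_k\hat\theta_k^*,\ \max_k\hat\theta_k^*\bigr]\Bigr\}\le\frac2{B+1}+Kb^2+KB\rho^{1/13}.
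\]
\end{itemize}
\end{theorem}

By (iii), the range of 39 half-sample estimates is an asymptotic 95\% confidence interval whenever $b\to0$ and $\rho\to0$. By (i), so is $C_\alpha$ with $\alpha=0.04999$. Since $K$ is absolute, these statements are uniform over every family of problems on which $b$ and $\rho$ tend to zero uniformly. The dimension of the data and of any nuisance parameter is irrelevant.

\subsection{An isoperimetric inequality for bootstrap probabilities}

In a regular problem $U$ is asymptotically uniform, that is, $\Phi^{-1}(U)$ is asymptotically standard normal. Theorem \ref{th:cover} is derived from the following result, which says that $\Phi^{-1}(U)$ cannot be more dispersed than that.

\begin{theorem}\label{th:iso}
Let $f$ be any measurable function of the weights and the data, with values in $[0,1]$, that does not involve $Z_i$ when $W_i=0$. Define $U$ and $R$ as above, and let $\rho>0$ satisfy $ER\le\rho$. Then there are a nondecreasing function $\psi:\R\to\R$ with Lipschitz constant at most $1$ and, on an extended probability space, a standard normal variable $N$ such that
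\[
P\bigl\{|U-\Phi(\psi(N))|>K\rho^{1/13}\bigr\}\le K\rho^{1/13}.
\]
\end{theorem}

Two inequalities are combined in the proof. The first concerns the weights and shows that the deletion differences of $\Phi^{-1}(U)$ have Euclidean norm at most about $1$. The second concerns the data and shows that a statistic with this property is no more dispersed than $N$. The constants match because the weights have variance one, or nearly so.

\subsection{Bounds for the influence term}

\begin{lemma}\label{lem:rho}
\begin{itemize}
\item[(i)] Under (H) we have $\rho\le\e$, where $\e$ is the probability that there is a retained observation whose deletion changes $\sgn(\hat\theta^*-\theta)$.
\item[(ii)] Let the $Z_i$ be i.i.d., and partition the sample space into cells $A$ with $nP(Z_1\in A)\ge m\ge1$. Let $f'$ be any function of the cell counts of the resample, with values in $[0,1]$. Then, under both (H) and (E),
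\[
\rho\le K\bigl\{m^{-1/2}+ne^{-m/8}+(E|f-f'|)^{1/2}\bigr\}.
\]
\end{itemize}
\end{lemma}

Part (i) turns Theorem \ref{th:cover}(i) into \eqref{headline}. By part (ii), $\rho\to0$ for \emph{every} estimator computed from a table whose expected counts are at least $9\log n$, even if there are of the order of $n/\log n$ cells. For such data the median bias is the only obstacle to the validity of Efron's percentile interval.

\subsection{Exactness and length}

The next result shows when the intervals are conservative. We consider a sequence of problems and suppress its index.

\begin{theorem}\label{th:exact}
Under (H) or (E), suppose that $\rho\to0$, $b\to0$ and $P(\hat\theta^*=\theta)\to0$. The following are equivalent.
\begin{itemize}
\item[(a)] For some $B\ge2$, the probability in Theorem \ref{th:cover}(iii) tends to $2/(B+1)$.
\item[(b)] $U$ is asymptotically uniform on $[0,1]$, so that the percentile bounds are asymptotically exact at all levels.
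\item[(c)] There are centered variables $\ell_i=\ell_{ni}(Z_i)$, which satisfy Lindeberg's condition and $\sum_iE\ell_i^2\to1$, such that
\[
P\Bigl\{\sgn(\hat\theta^*-\theta)=\sgn\Bigl(\sum_iW_i\ell_i\Bigr)\Bigr\}\to1 .
\]
\end{itemize}
\end{theorem}

Conservativeness never affects the order of the length. If $C_\alpha$ is not contained in $[\theta-x,\theta+x]$, then $P^*(|\hat\theta^*-\theta|>x)\ge\alpha/2$. By Markov's inequality,
\begin{equation}\label{length}
P\bigl\{C_\alpha\not\subset[\theta-x,\theta+x]\bigr\}\le\frac2\alpha\,P\{|\hat\theta^*-\theta|>x\}.
\end{equation}
So the interval shrinks at the rate of the estimator, which the user need not know.

\begin{remark}
Suppose that the data are i.i.d.\ and $\hat\theta=\theta+n^{-1}\sum_i\ell(Z_i)+o_p(n^{-1/2})$, where $\ell(Z_1)$ has mean zero and variance $\sigma^2\in(0,\infty)$. Applying this expansion to a half-sample gives
\[
\hat\theta^*=\hat\theta+n^{-1}\sum_i(W_i-1)\ell(Z_i)+o_p(n^{-1/2}).
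\]
The endpoints of $C_\alpha$ under (H) are therefore $\hat\theta\pm\Phi^{-1}(1-\alpha/2)\sigma n^{-1/2}+o_p(n^{-1/2})$, which is the Wald interval.
\end{remark}

\section{Pointwise confidence intervals in the current status model}\label{sec:cs}

Let $Z_i=(T_i,\Delta_i)$ and $\theta=F_0(t)$. We take $\hat\theta^*=\hat F_n^*(t)$, the value of the resampled MLE at the last inspection time of the resample that does not exceed $t$, or $0$ if there is none. Besides (H) and (E) we consider a third scheme.
\begin{itemize}
\item[(M)] \emph{Resampling from the MLE.} Keep the $T_i$, and draw independent Bernoulli variables $\Delta_i^*$ with success probabilities $\hat F_n(T_i)$.
\end{itemize}

\begin{theorem}\label{th:cs}
Let $G$ be continuous, with a positive derivative at $t$, and let $0<F_0(t)<1$. Suppose that, for some $c>0$ and $\gamma>0$,
\begin{equation}\label{local}
F_0(t+u)-F_0(t)=\{c+o(1)\}\,\sgn(u)\,|u|^\gamma,\qquad u\to0 .
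\end{equation}
Then, under each of (H), (E) and (M), and for every $\alpha\in(0,1)$,
\[
\limsup_{n\to\infty}P\{F_0(t)<\min C_\alpha\}\le\frac\alpha2,\qquad
\limsup_{n\to\infty}P\{F_0(t)>\max C_\alpha\}\le\frac\alpha2 .
\]
The length of $C_\alpha$ is $O_p(n^{-\gamma/(2\gamma+1)})$.
\end{theorem}

The usual assumption $F_0'(t)>0$ is the case $\gamma=1$. The interval uses no bandwidth, no tables, and no knowledge of $c$, $\gamma$ or $G$.

\begin{remark}
Condition \eqref{local} makes the MLE asymptotically median unbiased. That property cannot be expected at a point where, for instance, the left and right derivatives of $F_0$ differ.
\end{remark}

\begin{remark}
Inspection times are often recorded on a grid, and the limit law of the MLE then depends on the spacing (Tang, Banerjee and Kosorok, 2012). If all cells $(T,\Delta)$ have expected count at least $9\log n$, then $\rho\to0$ under (H) and (E), by Lemma \ref{lem:rho}(ii). Theorem \ref{th:cover} then applies without a choice between the regimes, and only the median bias has to be checked.
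\end{remark}

\section{Further examples}\label{sec:other}

\subsection{M-estimators}

Let the $Z_i$ be i.i.d., and put $M_n(\vartheta)=\sum_im_\vartheta(Z_i)$, where $\vartheta$ ranges over an arbitrary set. Let $\tau$ be a real function on that set, and let $\theta=\tau(\vartheta_0)$. Limit theorems for M-estimators usually apply to all approximate maximizers. For half-sampling, such a theorem supplies both of our conditions.

\begin{corollary}\label{cor:M}
Let $|m_\vartheta|\le1$, and let $\hat\theta=\tau(\hat\vartheta)$ with $M_n(\hat\vartheta)\ge\sup M_n-1$. Suppose that every sequence of estimators $\tilde\vartheta$ with $M_n(\tilde\vartheta)\ge\sup M_n-3$ satisfies $P\{\tau(\tilde\vartheta)<\theta\}\to\frac12$ and $P\{\tau(\tilde\vartheta)>\theta\}\to\frac12$. Then $b\to0$ and $\rho\to0$ under (H).
\end{corollary}

\begin{proof}
The estimate $\hat\vartheta$ and its $n$ leave-one-out versions all maximize $M_n$ up to $3$. Let $\tau^-$ and $\tau^+$ be the smallest and largest of their values under $\tau$. Then
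\[
P\{\tau^-\le\theta\le\tau^+\}=1-P\{\tau^->\theta\}-P\{\tau^+<\theta\}\to0 .
\]
A half-sample is an i.i.d.\ sample whose size tends to infinity, so Lemma \ref{lem:rho}(i) applies.
\end{proof}

For cube root estimators we can also treat Efron's bootstrap. Let $\vartheta\in\R^p$ and $\tau(\vartheta)=c^\top\vartheta$. Given scale factors $r_n$ and $s_n$, put $m_{n,u}=(m_{\vartheta_0+u/r_n}-m_{\vartheta_0})/s_n$ and
\[
\YY_n(u)=\sum_im_{n,u}(Z_i),\qquad \BB_n^*(u)=\sum_i(W_i-1)m_{n,u}(Z_i).
\]
Let $\hat\vartheta^*$ maximize $\sum_iW_im_\vartheta(Z_i)$ up to $o_p(s_n)$. Processes converge in the topology of uniform convergence on compact sets.

\begin{theorem}\label{th:M}
Under (H) or (E), assume the following.
\begin{itemize}
\item[(a)] $\YY_n$ converges in distribution to a continuous Gaussian process $\YY$, and $\YY(-\,\cdot)$ has the same law as $\YY$.
\item[(b)] Given the data, $\BB_n^*$ converges in distribution, in probability, to an independent copy $\BB'$ of $\YY-E\YY$.
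\item[(c)] $r_n(\hat\vartheta^*-\vartheta_0)=O_p(1)$. Almost surely, $\YY+\BB'$ tends to $-\infty$ at infinity and has a unique maximizer $\hat u$, with $c^\top\hat u\ne0$.
\end{itemize}
Then the two one-sided error probabilities of $C_\alpha$ are asymptotically at most $\alpha/2$.
\end{theorem}

With $r_n=s_n=n^{1/3}$ this is the setting of Kim and Pollard (1990), which includes Manski's maximum score estimator. It is also the setting in which Abrevaya and Huang (2005) proved that the bootstrap is inconsistent.

\subsection{Two failures}

Neither term of \eqref{defrho} can be dropped.

Let the $Z_i$ be uniform on $[0,\theta]$. Under (H), let $\hat\theta^*$ be $2^{1/m}$ times the largest of the $m$ retained observations. This estimate is median unbiased. Fix $\delta>0$. On the event $\max_iZ_i<\theta\{1-(2\log2+\delta)/n\}$ we have $P^*(\hat\theta^*<\theta)\to1$, and this event has limiting probability $e^{-\delta}/4$. So the limiting coverage is at most $3/4$, for every $\alpha$. Here single observations are decisive.

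Next let the $Z_i$ be standard normal and $\theta=0$. Under (E), let $\hat\theta^*$ be the mean of the \emph{distinct} values in the resample. Then $b=0$ and no single observation matters. But $\hat\theta^*$ is the mean of a subsample that contains a fraction $1-e^{-1}+o_p(1)$ of the data, so its conditional variance is asymptotic to $1/\{(e-1)n\}$. The 95\% interval has limiting coverage $2\Phi(1.96/\sqrt{e-1})-1\approx0.865$. Here the ties are to blame, and half-sampling removes the problem.

\section{Concluding remarks}\label{sec:remarks}

Consistency of the bootstrap is not needed for the validity of the percentile interval. Apart from the small term of order $\alpha^4$ in Theorem \ref{th:cover}(i), undercoverage has only three possible causes: median bias, decisive observations and, for Efron's scheme, sensitivity to ties. A slow rate or a non-normal limit can only make the interval conservative. In particular, the ordinary bootstrap can be used for the MLE in the current status model.

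The results have limits. We have not optimized the exponent $1/13$ or the constant $K$, and the bound should not be read as a numerical guarantee at moderate sample sizes. We do not know whether the term of order $\alpha^4$ is necessary. We give no upper bound on the amount of overcoverage, beyond the control of the length in \eqref{length}. Finally, the percentile method does not remove bias, so the smoothed MLE still requires undersmoothing or a bias correction.

\section{Appendix}\label{sec:app}

\subsection{Proof of Theorem \ref{th:iso}}

Let $I=\varphi\circ\Phi^{-1}$, with $I(0)=I(1)=0$. This function is concave and symmetric about $1/2$, and it satisfies $I'=-\Phi^{-1}$ and $I''=-1/I$. Let $0<\delta\le1/4$ and $v\in[\delta,1-\delta]$. By concavity and the standard bounds on Mills' ratio,
\begin{equation}\label{Ifacts}
\frac1{I(v)}\le\frac K\delta,\qquad \frac{|I'(v)|}{I(v)^2}\le\frac K{\delta^2},\qquad I(\delta)\le K\delta\log\frac1\delta .
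\end{equation}
Also, $|I(u)-I(u')|\le I(\delta)$ for all $u,u'\in[0,1]$ with $|u-u'|\le\delta$.

We use three lemmas, which are proved in Section \ref{sec:lemmas}. The first two hold conditionally on the data.

\begin{lemma}\label{lem:groups}
Partition $\{1,\dots,n\}$ into groups of at least $k$ elements. Let $f$ be a real function of the sums of the weights over the groups, and put $\|f\|_*=(E^*f^2)^{1/2}$. Then $\|a\|\le\|f\|_*$ and $R\le Kk^{-1/2}\|f\|_*$. In particular, taking $k=1$, we have $R\le K$ and $\|d\|\le K$ whenever $0\le f\le1$.
\end{lemma}

\begin{lemma}\label{lem:level1}
If $0\le f\le1$, then $\|d\|\le I(U)+K\sqrt R$.
\end{lemma}

\begin{lemma}\label{lem:bobkov}
Let $g,g_1,\dots,g_n$ be functions of the data with values in $[\delta,1-\delta]$, where $0<\delta\le1/4$ and $g_i$ does not depend on $Z_i$. Put $\nabla g=(g-g_i)_{i\le n}$. Then
\[
I(Eg)\le E\sqrt{I(g)^2+\|\nabla g\|^2}+K\delta^{-2}\sum_iE|g-g_i|^3 .
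\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:iso}]
Put $\eta=\rho^{1/12}$ and $L=\log(1/\eta)$. We may assume that $\eta$ is smaller than any given absolute constant, since otherwise the assertion is trivial. Define
\[
V=\eta+(1-2\eta)U,\quad V_i=\eta+(1-2\eta)U_i,\quad Q=\Phi^{-1}(V),\quad Q_i=\Phi^{-1}(V_i),
\]
and $\nabla Q=(Q-Q_i)_{i\le n}$. The first two derivatives of $\Phi^{-1}$ are $1/I$ and $-I'/I^2$. Taylor's formula, \eqref{Ifacts} and the bound $\|d\|\le K$ give
\begin{equation}\label{Qtaylor}
|Q-Q_i|\le K\eta^{-1}|d_i|,\qquad \Bigl\|\nabla Q-\frac{(1-2\eta)\,d}{I(V)}\Bigr\|\le K\eta^{-2}R .
\end{equation}
Lemma \ref{lem:level1}, applied to $\eta+(1-2\eta)f$, gives $(1-2\eta)\|d\|\le I(V)+K\sqrt R$. Since $R\le K$, it follows that
\begin{equation}\label{Qlip}
\|\nabla Q\|\le1+K\eta^{-2}\sqrt R .
\end{equation}

Let $N'$ be a standard normal variable, independent of the data, and let $\Lambda$ be the distribution function of $Q+\eta N'$. Fix $x\in\R$ and put $\xi=(x-Q)/\eta$. Then
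\[
\Lambda(x)=E\Phi(\xi),\qquad \Lambda'(x)=\eta^{-1}E\varphi(\xi).
\]
We apply Lemma \ref{lem:bobkov} with $\delta=\eta^2$, with $g=\delta+(1-2\delta)\Phi(\xi)$, and with $g_i$ defined in the same way from $Q_i$. By Taylor's formula,
\[
|g-g_i|\le\eta^{-1}\varphi(\xi)|Q-Q_i|+K\eta^{-2}(Q-Q_i)^2 .
\]
Together with \eqref{Qtaylor} and \eqref{Qlip}, this yields
\[
\|\nabla g\|\le\eta^{-1}\varphi(\xi)+K\eta^{-3}\sqrt R+K\eta^{-4}R .
\]
We also have $|g-g_i|\le K\eta^{-2}|d_i|$, so that $\sum_i|g-g_i|^3\le K\eta^{-6}R$.

Next, $I(g)\le\varphi(\xi)+I(\delta)$. Moreover $I(Eg)\ge I(\Lambda(x))$, because $Eg$ is at least as close to $1/2$ as $\Lambda(x)$. Bound the square root in Lemma \ref{lem:bobkov} by $I(g)+\|\nabla g\|$, and use $ER\le\eta^{12}$. The result is
\begin{equation}\label{diffineq}
I(\Lambda(x))\le(1+\eta)\Lambda'(x)+K\eta^2L,\qquad x\in\R .
\end{equation}

The function $\Lambda$ is smooth, with a positive derivative. Put $y=\Lambda^{-1}\circ\Phi$ and $N=y^{-1}(Q+\eta N')$. Then $N$ is standard normal. Define $x_0\in[1,\sqrt{2L}]$ by $\varphi(x_0)=\eta$. Since $I(\Lambda(y(x)))=\varphi(x)$, inequality \eqref{diffineq} gives, for $|x|\le x_0$,
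\[
y'(x)=\frac{\varphi(x)}{\Lambda'(y(x))}\le\frac{1+\eta}{1-K\eta^2L/\varphi(x)}\le1+\eta',
\]
where $\eta'\le K\eta L$. Put $\psi(x)=y(0)+\{y(x)-y(0)\}/(1+\eta')$ on $[-x_0,x_0]$, and extend $\psi$ by constants. This function is nondecreasing and $1$-Lipschitz, and $|\psi-y|\le\eta'x_0$ on $[-x_0,x_0]$.

The event $\{|N|\le x_0,\ |N'|\le x_0\}$ has probability at least $1-4\eta$. On this event $|Q-\psi(N)|\le(\eta+\eta')x_0$. Since $|U-\Phi(Q)|\le\eta$, we obtain there
\[
|U-\Phi(\psi(N))|\le K\eta L^{3/2}\le K\rho^{1/13}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:cover}}

Apply Theorem \ref{th:iso} to the function \eqref{deff}. If $\rho=0$, apply it with a positive upper bound and let that bound tend to zero. Write $\kappa=K\rho^{1/13}$ for the error in that theorem, which we may assume to be small. Put $\tilde U=\Phi(\psi(N))$ and $\tilde b=|E\tilde U-\frac12|$, so that $\tilde b\le b+2\kappa$. By the definition of $C_\alpha$,
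\begin{equation}\label{miss}
\{\theta<\min C_\alpha\}\subset\{U<\alpha/2\},\qquad \{\theta>\max C_\alpha\}\subset\{U>1-\alpha/2\}.
\end{equation}

\emph{Part (i).} Let $0<\beta<1/2$ and $z=\Phi^{-1}(1-\beta)$. We claim that
\begin{equation}\label{twosided}
P\{|\psi(N)|\ge z\}\le2\beta+7\Bigl(\frac{\tilde b+\beta^2}{1-2\beta}\Bigr)^2 .
\end{equation}
This is clear if both tails have probability at most $\beta$. If one tail has probability $1$, then $\tilde b\ge\frac12-\beta$, and the right side exceeds $1$.

In the remaining case we may assume, by symmetry, that $\{\psi\le-z\}=(-\infty,x-z]$ for some $x>0$. The Lipschitz property gives $\psi(u)\le\max(-z,u-x)$ for all $u$. Hence
\begin{equation}\label{secondorder}
P\{|\psi(N)|\ge z\}\le\Phi(x-z)+\Phi(-x-z)\le2\beta+x^2/4,
\end{equation}
where we used $|\varphi'|\le1/4$. Put $s=\Phi(x/\sqrt2)-\frac12$. Then $E\Phi(N-x)=\frac12-s$, and
\[
\Phi(x-z)\le\beta+2\Phi(x/2)-1\le\beta+2s .
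\]
The upper bound on $\psi$ therefore gives
\[
\tfrac12-\tilde b\le E\tilde U\le E\Phi(N-x)+\beta\,\Phi(x-z)\le\tfrac12-s+\beta^2+2\beta s .
\]
So $s\le(\tilde b+\beta^2)/(1-2\beta)$.

If $s\ge2/5$, then $7s^2>1$ and \eqref{twosided} holds. If $s<2/5$, the convexity of $\Phi^{-1}$ on $[\frac12,1)$ gives $x\le\frac52\sqrt2\,\Phi^{-1}(0.9)\,s\le5s$. Then \eqref{twosided} follows from \eqref{secondorder}.

Now take $\beta=\alpha/2+\kappa$. By \eqref{miss}, $P\{\theta\notin C_\alpha\}\le P\{|\psi(N)|\ge z\}+\kappa$. Since $7/(1-\alpha)^2\le11$ for $\alpha\le1/5$, part (i) follows.

\emph{Part (ii).} We have $P\{\tilde U\ge\frac12-\kappa\}\ge\frac12-\kappa$. As $\psi$ is nondecreasing and $1$-Lipschitz, this implies $\psi(0)\ge-K\kappa$. Hence $\tilde U\ge\min\{\Phi(N),\frac12\}-K\kappa$, and $P\{U<\alpha/2\}\le\alpha/2+K\kappa$. The other tail is treated in the same way.

\emph{Part (iii).} The probability to be bounded is at most $E\Gamma(U)$, where $\Gamma(u)=u^B+(1-u)^B$. This function is convex and $B$-Lipschitz, so $E\Gamma(U)\le E\Gamma(\tilde U)+2B\kappa$.

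Choose $s$ such that $E\Phi(N+s)=\Phi(s/\sqrt2)$ equals $E\tilde U$. Since the means agree, $\psi(x_0)=x_0+s$ for some $x_0$. For every $x$, the value $\psi(x)$ then lies between $x_0+s$ and $x+s$. By convexity,
\[
\Gamma(\Phi(x+s))-\Gamma(\Phi(\psi(x)))\ge\Gamma'(\Phi(x_0+s))\,\{\Phi(x+s)-\Phi(\psi(x))\}.
\]
Taking expectations gives
\begin{equation}\label{convexorder}
E\Gamma(\tilde U)\le E\Gamma(\Phi(N+s)).
\end{equation}
For $B\ge2$ the function $\Gamma$ is strictly convex, and equality forces $\psi(x)\equiv x+s$.

The right side of \eqref{convexorder} is an even function of $s$, equal to $2/(B+1)$ at zero. Its second derivative is at most $E|N^2-1|\le1$ in absolute value. Finally, $|s|\le K\tilde b$ if $\tilde b\le1/4$, and otherwise the assertion is trivial. \qed

\subsection{Proof of Theorem \ref{th:exact}}

\emph{(a) $\Leftrightarrow$ (b).} The probability in (a) is $E\Gamma(U)+o(1)$, so (b) implies (a). Conversely, by Theorem \ref{th:iso} and the Arzel\`a--Ascoli theorem, every weak limit of $U$ has the form $\Phi(\psi(N))$, with mean $1/2$ and with $\psi$ nondecreasing and $1$-Lipschitz. Under (a), equality holds in \eqref{convexorder} with $s=0$. So $\psi$ is the identity.

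\emph{(c) $\Rightarrow$ (b).} Lindeberg's condition gives $\sum_i\ell_i\to N(0,1)$ in distribution. It also gives $\|\ell\|\to1$ and $\max_i|\ell_i|\to0$ in probability. Put $S=\sum_i\ell_i(W_i-1)$. Under (H), $S$ is a sum of conditionally independent terms. Under (E) the same is true of the representation $S=\sum_k(\ell_{J_k}-\bar\ell\,)$, where $\bar\ell$ is the average of the $\ell_i$ and $n\bar\ell^{\,2}\to0$ in probability. By \eqref{meanclt} below, the conditional law of $S$ tends to $N(0,1)$ in Wasserstein distance, in probability. Hence $U=\Phi(-\sum_i\ell_i)+o_p(1)$.

\emph{(b) $\Rightarrow$ (c).} We use the notation of the proof of Theorem \ref{th:iso}, with a positive upper bound $\rho\to0$. By \eqref{Qlip}, $E\|\nabla Q\|^2\le1+o(1)$. Write the Hoeffding decomposition of $Q$ as
\[
Q=EQ+\sum_i\ell_i+Q',\qquad \ell_i=E(Q\mid Z_i)-EQ,
\]
where $Q'$ collects the terms of order two and higher. Let $E_i$ denote integration over $Z_i$. Then
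\[
\operatorname{Var}Q=E\|\ell\|^2+EQ'^2,\qquad
E\|\nabla Q\|^2\ge\sum_iE(Q-E_iQ)^2\ge E\|\ell\|^2+2EQ'^2 .
\]
Under (b), $Q$ is asymptotically standard normal. Its variance is bounded, so $EQ\to0$ and $\liminf\operatorname{Var}Q\ge1$. It follows that $EQ'^2\to0$, $E\|\ell\|^2\to1$ and $E\|\nabla Q\|^2\to1$.

Since $Q_i$ is independent of $\ell_i$, we have $E\{\ell_i(Q-Q_i)\}=E\ell_i^2$. Therefore
\[
E\|\nabla Q-\ell\|^2=E\|\nabla Q\|^2-E\|\ell\|^2\to0 .
\]
By \eqref{Qlip} and $E\|\nabla Q\|^2\to1$, we get $\|\nabla Q\|\to1$ in $L_2$. Thus $\|\ell\|\to1$ in $L_2$. By \eqref{Qtaylor}, $\max_i|\ell_i|\to0$ in probability. These two facts imply Lindeberg's condition.

By \eqref{Qtaylor} and $\|d-a\|\le R$, we also have $\|a-\varphi(Q)\ell\|\to0$ in probability. With $S$ as above, $E^*fS=\sum_i\ell_ia_i=\varphi(Q)+o_p(1)$. Consequently
\begin{align*}
E^*\bigl\{|f-1_{\{S+Q>0\}}|\,|S+Q|\bigr\}&=E^*(S+Q)_+-E^*\{f(S+Q)\}\\
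&=\varphi(Q)+Q\Phi(Q)-\varphi(Q)-QU+o_p(1)=o_p(1).
\end{align*}
The limit law of $S+Q$ is continuous, and $S+Q=\sum_iW_i\ell_i+o_p(1)$. Hence $E|f-1_{\{\sum_iW_i\ell_i>0\}}|\to0$. This is (c), with $-\ell_i$ in place of $\ell_i$. \qed

\subsection{Proofs of Theorems \ref{th:cs} and \ref{th:M}}

In these two theorems the limit experiment is Gaussian, and we can use the classical form of the isoperimetric inequality. It states that if a set has standard Gaussian measure at least $1/2$, then its closed $z$-neighborhood has measure at least $\Phi(z)$ (Borell, 1975; Sudakov and Tsirelson, 1978).

\begin{lemma}\label{lem:gauss}
Let $\xi$ and $\xi'$ be independent standard normal vectors in $\R^k$. Let $\Pi:\R^k\to\R^k$ be $1$-Lipschitz, and let $f:\R^k\to[0,1]$ be measurable. Suppose that $U=E\{f(\Pi(\xi)+\xi')\mid\xi\}$ has the same law as $1-U$. Then $P\{U<\beta\}\le\beta$ for $\beta\le1/2$.
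\end{lemma}

\begin{proof}
The function $u(x)=Ef(x+\xi')$ has gradient $E\{f(x+\xi')\xi'\}$. By the Neyman--Pearson lemma, the norm of this gradient is at most $I(u(x))$. So $\Phi^{-1}(U)$ is a $1$-Lipschitz function of $\xi$. It is nonnegative on a set of measure at least $1/2$, and hence at least $-z$ on the $z$-neighborhood of that set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cs}]
\emph{Step 1: the switch relation.} Replacing $T_i$ by $G(T_i)$ preserves the estimators and the form of \eqref{local}. We may therefore assume that $G$ is uniform on $[0,1]$. Put $\sigma^2=\theta(1-\theta)$, and define $h$ by $nch^{\gamma+1}/(\gamma+1)=\sigma\sqrt{nh}$. For numbers $z_i$, and for $t+hu\in[0,1]$, put
\[
\mathcal S[z](u)=\frac1{\sigma\sqrt{nh}}\sum_iz_i\bigl(1_{\{T_i\le t+hu\}}-1_{\{T_i\le t\}}\bigr).
\]
Under (H) and (E) define
\[
\YY_n=\mathcal S[\Delta_i-\theta],\qquad \BB_n^*=\mathcal S[(W_i-1)(\Delta_i-\theta)],
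\]
and under (M) define
\[
\YY_n=\mathcal S[\hat F_n(T_i)-\theta],\qquad \BB_n^*=\mathcal S[\Delta_i^*-\hat F_n(T_i)].
\]
In each case $\YY_n+\BB_n^*$ is the rescaled cumulative sum of the resampled indicators minus $\theta$. Let
\[
D(x)=\inf_{u\ge0}x(u)-\inf_{u\le0}x(u).
\]
The MLE is the slope of the greatest convex minorant of the cumulative sum diagram (Groeneboom and Wellner, 1992). Hence $D(\YY_n+\BB_n^*)<0$ implies $\hat F_n^*(t)<\theta$, and $D(\YY_n+\BB_n^*)>0$ implies $\hat F_n^*(t)>\theta$.

\emph{Step 2: the local processes.} Let $\BB$ and $\BB'$ be independent two-sided Brownian motions. Under (H) and (E), let $\YY(u)=\BB(u)+|u|^{\gamma+1}$. Under (M), let $\YY$ be the greatest convex minorant of that process, shifted to vanish at zero. We claim that, for some $c'>0$,
\begin{align}
&\YY_n\stackrel{\mathcal D}{\longrightarrow}\YY,&&\sup_u\{c'|u|^{\gamma+1}-\YY_n(u)\}=O_p(1),\label{Yconv}\\
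&\BB_n^*\stackrel{\mathcal D}{\longrightarrow}\BB'\text{ given the data, in probability},&&\sup_u\frac{|\BB_n^*(u)|}{1+|u|}=O_p(1).\label{Bconv}
\end{align}

Put $\nu_n=\sigma(nh)^{-1/2}\mathcal S[1]$. Since $nh\to\infty$, Chebyshev's inequality on a geometric grid shows that $\nu_n(u)/u\to1$ in probability, uniformly for $|u|$ bounded away from zero. By \eqref{local}, the drift $\mathcal S[F_0(T_i)-\theta]$ tends to $|u|^{\gamma+1}$ locally uniformly, in probability. By \eqref{local} and monotonicity, $|F_0(x)-\theta|$ is at least a positive multiple of $|x-t|^\gamma$ on $[0,1]$. So, with probability tending to one, the drift is at least a positive multiple of $|u|^{\gamma+1}$ for all $|u|\ge1$.

Given the $T_i$, the process $\mathcal S[\Delta_i-F_0(T_i)]$ has independent centered increments, with variance at most $|\nu_n(u)|/\sigma^2$ at $u$. It converges to $\BB$ by the Lindeberg form of Donsker's theorem. Kolmogorov's inequality on the ranges $|u|\le2^j$ shows that its ratio to $1+|u|$ is uniformly $O_p(1)$. This proves \eqref{Yconv} under (H) and (E).

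Under (M), the points $(\nu_n(u),\YY_n(u))$ lie on the shifted convex minorant of the points $(\nu_n(u),\mathcal S[\Delta_i-\theta](u))$. Suppose that continuous functions converge locally uniformly and have a common lower bound $c'|u|^{\gamma+1}-c''$. Then their Legendre transforms converge. So their convex minorants converge locally uniformly, and obey the same lower bound. This gives \eqref{Yconv} under (M). The slopes of the minorants are then locally bounded in probability, so $\hat F_n(t+hu)\to\theta$ locally uniformly in $u$, in probability.

Under (H) and (M), $\BB_n^*$ has independent centered increments given the data, and its conditional variance tends to $|u|$. So \eqref{Bconv} follows from the same two theorems. The same holds for independent Poisson weights $W_i'$ with mean one. Under (E), let $W_i'$ count the occurrences of $i$ among the first $n'$ draws, where $n'$ is Poisson with mean $n$. The process $|\mathcal S[\,|W_i-W_i'|\,]|$ is monotone on each half-line and has expectation at most $\sqrt h\,|u|/\sigma$. Summing over dyadic ranges shows that its ratio to $1+|u|$ is uniformly $O_p(\sqrt h\log(1/h))=o_p(1)$. Hence \eqref{Bconv} holds under (E).

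\emph{Step 3: the bootstrap probability.} Almost surely $D(\YY+\BB')\ne0$. Indeed, the two infima are negative, and are therefore attained away from zero. For $\delta>0$, the difference of the infima over $u\ge\delta$ and $u\le-\delta$ has a continuous law, because it equals $\BB'(\delta)$ plus an independent variable.

Let $D_M$ be $D$ with both infima restricted to $[-M,M]$. Let $\chi$ be continuous and nonincreasing, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[1,\infty)$. By \eqref{Yconv} and \eqref{Bconv}, for fixed $M$ and $\delta$,
\[
E^*\chi\bigl(D_M(\YY_n+\BB_n^*)/\delta\bigr)\stackrel{\mathcal D}{\longrightarrow}E\bigl\{\chi\bigl(D_M(\YY+\BB')/\delta\bigr)\mid\YY\bigr\}.
\]
By the growth bounds, $D_M=D$ for these processes with probability close to one if $M$ is large. Letting $M\to\infty$ and $\delta\to0$, we find that
\begin{equation}\label{Ulimit}
P^*\{\hat F_n^*(t)\le\theta\}\stackrel{\mathcal D}{\longrightarrow}U_\infty=P\{D(\YY+\BB')<0\mid\YY\}.
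\end{equation}
In the same way, $P^*\{\hat F_n^*(t)\ge\theta\}$ converges to $1-U_\infty$.

\emph{Step 4: the limit.} Define $U^{(k)}$ like $U_\infty$, but compute the infima, and under (M) also the minorant, on the grid $\{j/k:|j|\le k^2\}$. Give weight $1/2$ to the event $D=0$. The continuity statements above show that $U^{(k)}\to U_\infty$ in probability.

Multiplied by $\sqrt k$, the grid increments of $\BB$ and $\BB'$ are standard normal vectors $\xi$ and $\xi'$. Those of $\BB+|u|^{\gamma+1}$ are $\xi+v$ for a fixed vector $v$. Those of the minorant are the Euclidean projection of $\xi+v$ on the cone of nondecreasing vectors, and this projection is $1$-Lipschitz. The reflection $u\mapsto-u$ shows that $U^{(k)}$ and $1-U^{(k)}$ have the same law. By Lemma \ref{lem:gauss}, $P\{U^{(k)}<\beta\}\le\beta$ for all $\beta\le1/2$.

Letting $k\to\infty$ gives the same bound for $U_\infty$ and for $1-U_\infty$. As it holds for all $\beta\le1/2$, we also have $P\{U_\infty\le\alpha/2\}\le\alpha/2$, and likewise for $1-U_\infty$. The two coverage statements now follow from \eqref{Ulimit}.

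\emph{Step 5: the length.} Replacing $\theta$ by $\theta+x\sigma/\sqrt{nh}$ subtracts $x\nu_n^*(u)$ from the cumulative sum, where $\nu_n^*$ is the analogue of $\nu_n$ for the resample. For $x>0$, the new process is bounded below on $u\le0$ by a variable that is $O_p(1)$ and free of $x$. At $u=1$ it equals $O_p(1)-x\{1+o_p(1)\}$. So, for large $x$, $\hat F_n^*(t)<\theta+x\sigma/\sqrt{nh}$ with probability close to one. The lower bound is similar. Since $\sqrt{nh}$ is of order $n^{\gamma/(2\gamma+1)}$, the result follows from \eqref{length}, whose proof applies to all three schemes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:M}]
Put $D(x)=\sup_{c^\top u\ge0}x(u)-\sup_{c^\top u\le0}x(u)$, and let $D_M$ be its restriction to $\|u\|\le M$. By (c), $D(\YY+\BB')\ne0$ almost surely. By (a)--(c), the signs of $\hat\theta^*-\theta$ and $D_M(\YY_n+\BB_n^*)$ agree with probability tending to one as $n\to\infty$ and then $M\to\infty$. Step 3 above therefore gives \eqref{Ulimit}, with $\hat\theta^*$ in place of $\hat F_n^*(t)$.

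Now repeat Step 4 with increasing finite grids that are symmetric about zero and have a dense union. On such a grid, $\YY+\BB'=E\YY+A(\xi+\xi')$ for some matrix $A$. So Lemma \ref{lem:gauss} applies with $\Pi$ equal to the identity, and the required symmetry comes from (a).
\end{proof}

\subsection{Proofs of the remaining lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:groups}]
Under both schemes, $E^*\{\sum_ic_i(W_i-1)\}^2\le\|c\|^2$ for every vector $c$. Hence $\|a\|\le\|f\|_*$. The $a_i$ are constant on groups, so $\max_i|a_i|\le k^{-1/2}\|f\|_*$. Under (H) this completes the proof. Under (E) it remains to bound $\|d-a\|$.

For a set $A$ of indices, put
\[
q_A(j)=\frac{1-n1_{\{j\in A\}}/|A|}{n-1},\qquad r_A=\prod_{l=1}^n\{1+q_A(J_l)\}-1-\sum_{l=1}^nq_A(J_l).
\]
For $A=\{i\}$, the product equals $1_{\{W_i=0\}}/P(W_i=0)$ and the sum equals $-n(W_i-1)/(n-1)$. Therefore
\[
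d_i-a_i=\frac{a_i}{n-1}-E^*fr_{\{i\}} .
\]
Conditioning on the groups to which the draws belong shows that $E^*fr_{\{i\}}=E^*fr_A$, where $A$ is the group of $i$.

For two groups $A$ and $A'$, independence of the draws gives
\[
E^*r_Ar_{A'}=(1+x)^n-1-nx,\qquad x=E^*q_A(J_1)q_{A'}(J_1)=\frac{n1_{\{A=A'\}}/|A|-1}{(n-1)^2}.
\]
Since $|x|\le4/n$, this covariance is at most $Kn^2x^2$ in absolute value. So it is at most $K|A|^{-2}$ if $A=A'$, and at most $Kn^{-2}$ otherwise. Let $c$ be a unit vector and $c_A=\sum_{i\in A}c_i$. By the Cauchy--Schwarz inequality,
\[
E^*\Bigl(\sum_Ac_Ar_A\Bigr)^2\le K\sum_A\frac{c_A^2}{|A|^2}+\frac K{n^2}\Bigl(\sum_A|c_A|\Bigr)^2\le\frac Kk+\frac Kn .
\]
Hence $|\sum_ic_iE^*fr_{\{i\}}|\le Kk^{-1/2}\|f\|_*$. Taking the supremum over $c$ gives $\|d-a\|\le Kk^{-1/2}\|f\|_*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:level1}]
We use the mean central limit theorem (Goldstein, 2010). If $S$ is a sum of independent centered variables $\zeta_l$ with total variance one, then
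\begin{equation}\label{meanclt}
|E\chi(S)-E\chi(N)|\le\sum_lE|\zeta_l|^3\qquad\text{for every $1$-Lipschitz function }\chi .
\end{equation}
We may assume $a\ne0$, and then $0<U<1$. Put $c=a/\|a\|$ and $S=\sum_ic_i(W_i-1)$, so that $\|a\|=E^*fS$. Under (H), $S$ is a sum of independent terms $\pm c_i$. Under (E), $\sum_ia_i=0$, and $S=\sum_lc_{J_l}$ is a sum of independent centered terms. In both cases the variance is one. The third absolute moments add up to $\sum_i|c_i|^3\le R/\|a\|$, since $\max_i|a_i|\le R$.

For every $x$ we have $fS\le(S-x)_++xf$. Take $x=-\Phi^{-1}(U)$, for which $E(N-x)_+=I(U)-xU$. By \eqref{meanclt},
\[
\|a\|\le I(U)+R/\|a\|.
\]
This implies $\|a\|\le I(U)+\sqrt R$. Finally, $\|d\|\le\|a\|+R$ and $R\le K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bobkov}]
Let $y,c\in[\delta,1-\delta]$ and $x=y-c$. By \eqref{Ifacts}, the derivatives $I'''=I'/I^2$ and $(1/I)'$ are bounded by $K\delta^{-2}$ on this interval. The inequality $\sqrt{1+v^2}\ge1+v^2/2-|v|^3$ holds for all $v$. Hence
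\[
\sqrt{I(y)^2+x^2}\ge I(y)+\frac{x^2}{2I(c)}-K\delta^{-2}|x|^3\ge I(c)+I'(c)\,x-K\delta^{-2}|x|^3 .
\]
In the last step the quadratic terms cancel, because $I''=-1/I$. If $y$ is random and $c$ is constant, the concavity of $I$ now gives
\begin{equation}\label{onestep}
E\sqrt{I(y)^2+(y-c)^2}\ge I(Ey)-K\delta^{-2}E|y-c|^3 .
\end{equation}

Let $\mathcal F_k$ be generated by $Z_1,\dots,Z_k$, and put
\[
M_k=E(g\mid\mathcal F_k),\qquad D_{ik}=E(g-g_i\mid\mathcal F_k),\qquad
\Psi_k=\Bigl\{I(M_k)^2+\sum_{i\le k}D_{ik}^2\Bigr\}^{1/2}.
\]
Jensen's inequality for the Euclidean norm gives
\[
E(\Psi_k\mid\mathcal F_{k-1})\ge\Bigl[\Bigl\{E\Bigl(\sqrt{I(M_k)^2+D_{kk}^2}\Bigm|\mathcal F_{k-1}\Bigr)\Bigr\}^2+\sum_{i<k}D_{i,k-1}^2\Bigr]^{1/2}.
\]
The $Z_i$ are independent and $g_k$ does not depend on $Z_k$. So $M_k-D_{kk}=E(g_k\mid\mathcal F_k)$ is $\mathcal F_{k-1}$-measurable. We can therefore apply \eqref{onestep} conditionally on $\mathcal F_{k-1}$, with $y=M_k$ and $c=M_k-D_{kk}$. The Euclidean norm is $1$-Lipschitz and increasing in each nonnegative coordinate, and so
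\[
E\Psi_k\ge E\Psi_{k-1}-K\delta^{-2}E|D_{kk}|^3\ge E\Psi_{k-1}-K\delta^{-2}E|g-g_k|^3 .
\]
Sum over $k$, and note that $\Psi_0=I(Eg)$ and $\Psi_n^2=I(g)^2+\|\nabla g\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rho}]
(i) Let $S$ be the set of retained indices, and regard $f$ as a function of $S$. For every $i$,
\[
|d_i|\le\tfrac12E^*|f(S\cup\{i\})-f(S\setminus\{i\})|=E^*\bigl\{1_{\{i\in S\}}|f(S)-f(S\setminus\{i\})|\bigr\}.
\]
The right side is at most the conditional probability that some deletion changes the sign. Take the maximum over $i$, and then the expectation.

(ii) Given the data, $R$ is a seminorm in $f$. By Lemma \ref{lem:groups} with $k=1$,
\[
R(f)\le R(f')+K\|f-f'\|_*,
\]
and $E\|f-f'\|_*\le(E|f-f'|)^{1/2}$. There are at most $n$ cells. By Chernoff's bound, all of them contain at least $m/2$ observations, except with probability at most $ne^{-m/8}$. On that event Lemma \ref{lem:groups} gives $R(f')\le Km^{-1/2}$, and $R(f')\le K$ always.
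\end{proof}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Abrevaya, J. and Huang, J. (2005). On the bootstrap of the maximum score estimator. \emph{Econometrica} 73, 1175--1204.
\item Bakry, D. and Ledoux, M. (1996). L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Invent. Math.} 123, 259--281.
\item Banerjee, M. and Wellner, J. A. (2005). Confidence intervals for current status data. \emph{Scand. J. Statist.} 32, 405--424.
\item Bobkov, S. G. (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} 25, 206--214.
\item Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30, 207--216.
\item Cattaneo, M. D., Jansson, M. and Nagasawa, K. (2020). Bootstrap-based inference for cube root asymptotics. \emph{Econometrica} 88, 2203--2219.
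\item Chakraborty, M. and Ghosal, S. (2021). Coverage of credible intervals in nonparametric monotone regression. \emph{Ann. Statist.} 49, 1011--1028.
\item De, A., Mossel, E. and Neeman, J. (2016). Majority is stablest: discrete and SoS. \emph{Theory Comput.} 12, 1--50.
\item Deng, H., Han, Q. and Zhang, C.-H. (2021). Confidence intervals for multiple isotonic regression and other monotone models. \emph{Ann. Statist.} 49, 2021--2052.
\item Efron, B. (1981). Nonparametric standard errors and confidence intervals. \emph{Canad. J. Statist.} 9, 139--172.
\item Efron, B. (2014). Estimation and accuracy after model selection. \emph{J. Amer. Statist. Assoc.} 109, 991--1007.
\item Goldstein, L. (2010). Bounds on the constant in the mean central limit theorem. \emph{Ann. Probab.} 38, 1672--1689.
\item Groeneboom, P. and Hendrickx, K. (2016). Confidence intervals for the current status model. arXiv:1611.08299.
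\item Groeneboom, P. and Hendrickx, K. (2017). The nonparametric bootstrap for the current status model. \emph{Electron. J. Stat.} 11, 3446--3484.
\item Groeneboom, P. and Jongbloed, G. (2023). Credible intervals and bootstrap confidence intervals in monotone regression. arXiv preprint.
\item Groeneboom, P. and Wellner, J. A. (1992). \emph{Information Bounds and Nonparametric Maximum Likelihood Estimation}. Birkh\"auser, Basel.
\item Hartigan, J. A. (1969). Using subsample values as typical values. \emph{J. Amer. Statist. Assoc.} 64, 1303--1317.
\item Kim, J. and Pollard, D. (1990). Cube root asymptotics. \emph{Ann. Statist.} 18, 191--219.
\item Kosorok, M. R. (2008). Bootstrapping the Grenander estimator. \emph{IMS Collections} 1, 282--292.
\item Kuchibhotla, A. K., Balakrishnan, S. and Wasserman, L. (2024). The HulC: confidence regions from convex hulls. \emph{J. R. Stat. Soc. Ser. B} 86, 586--622.
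\item L\'eger, C. and MacGibbon, B. (2006). On the bootstrap in cube root asymptotics. \emph{Canad. J. Statist.} 34, 29--44.
\item Mammen, E. (1992). Bootstrap, wild bootstrap, and asymptotic normality. \emph{Probab. Theory Related Fields} 93, 439--455.
\item Mossel, E., O'Donnell, R. and Oleszkiewicz, K. (2010). Noise stability of functions with low influences: invariance and optimality. \emph{Ann. of Math.} 171, 295--341.
\item Politis, D. N. and Romano, J. P. (1994). Large sample confidence regions based on subsamples under minimal assumptions. \emph{Ann. Statist.} 22, 2031--2050.
\item Sen, B., Banerjee, M. and Woodroofe, M. (2010). Inconsistency of bootstrap: the Grenander estimator. \emph{Ann. Statist.} 38, 1953--1977.
\item Sen, B. and Xu, G. (2015). Model based bootstrap methods for interval censored data. \emph{Comput. Statist. Data Anal.} 81, 121--129.
\item Sudakov, V. N. and Tsirelson, B. S. (1978). Extremal properties of half-spaces for spherically invariant measures. \emph{J. Soviet Math.} 9, 9--18.
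\item Tang, R., Banerjee, M. and Kosorok, M. R. (2012). Likelihood based inference for current status data on a grid: a boundary phenomenon and an adaptive inference procedure. \emph{Ann. Statist.} 40, 45--72.
\end{list}}

\end{document}
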